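\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.25cm,bottom=2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{clause}[equation]{}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
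\newcommand{\fr}{\mathfrak r}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Restriction and induction of real A-packets]{Restriction, induction and tensor products of Arthur packets of real classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the archimedean form of Clozel's conjecture for general linear, unitary, symplectic and special orthogonal groups. If a member of an Arthur packet is restricted or induced along any embedding between such groups, or tensored with a member of another packet, then the spectrum of the result consists of members of Arthur packets with one and the same Arthur $SL_2$. There is no condition on the parameter or on the signature. For restrictions and tensor products we give a closed formula for the new $SL_2$. The Burger-Sarnak method would yield these results under the generalized Ramanujan conjecture. We replace that conjecture by a local theorem, proved by combining translation functors, Jacquet modules and primitive ideals.
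\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tempered representations of reductive groups are stable under the three basic operations of harmonic analysis: restriction, induction and tensor product. One expects the same of the much larger class of representations that lie in Arthur packets. The reason is global. Burger-Sarnak \cite{BS} showed that the three operations preserve the automorphic dual, and Arthur's conjectures describe this dual. Clozel \cite{Clo} observed that the two facts together predict a purely local phenomenon: the spectrum produced from a representation of Arthur type should again be of Arthur type, and the Arthur $SL_2$ should be \emph{constant} on it. He worked this out for unramified representations of $p$-adic groups, but the prediction makes sense for all members of all packets at every place.

For $p$-adic general linear groups and their Levi subgroups, the constancy of the $SL_2$ was proved by Venkatesh \cite{Ven}, and later by local methods by Lapid-Rogawski \cite{LR}. The same expectation underlies the conjecture of Sakellaridis-Venkatesh \cite{SV} on spherical varieties and the non-tempered branching problem of Gan-Gross-Prasad \cite{GGP}. For real groups, Benoist-Kobayashi \cite{BK} decided when $L^2$ of a reductive homogeneous space is tempered.

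Individual packets of real groups are by now well understood. For classical groups they were constructed by Arthur \cite{Art}, Mok \cite{Mok} and Moeglin-Renard \cite{MR17,MR18,MR19,MR20}, and their unitarity for all real groups is due to Adams-Ionov-Mason-Brown-Vogan \cite{AIMV}. Deng-Huang-Xu-Zhao \cite{DHXZ} relate the packets of $U(p,q)$ to $p$-adic ones by comparing translation functors with Jacquet functors. Our aim is to relate the packets of \emph{different} real groups. The endoscopic classification does not suffice for this, because it allows complementary series at infinity. Excluding them from the automorphic spectrum is the Ramanujan conjecture for $GL_N$, which contains Selberg's eigenvalue conjecture. We exclude them from restrictions and inductions by a local argument.

\subsection{Main results}

By a \emph{classical group} we mean a finite product of groups
\[
GL_n(\R),\quad GL_n(\C),\quad U(p,q),\quad Sp_{2n}(\R),\quad Sp_{2n}(\C),\quad SO(p,q),\quad SO_n(\C),
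\]
regarded as a real algebraic group. If $G$ is classical, so is its complexification $G_\C$. Let $\ft$ be a Cartan subalgebra of $\fg=\operatorname{Lie}G_\C$, let $X^*\subset\ft^*$ be the character lattice, and let $\rho_G$ be the half sum of positive roots. The \emph{type} of an Arthur parameter $\psi:W_\R\times SL_2(\C)\to{}^LG$ is the dominant weight
\[
c(\psi)\in\ft^*\quad\text{conjugate to}\quad d\psi\big(\diag(\tfrac12,-\tfrac12)\big).
\]
It determines $\psi|_{SL_2(\C)}$, and is encoded by one partition for each factor of $G$. Let $\Art_c(G)$ be the union of the packets $\Pi_\psi(G)$ with $c(\psi)=c$.

Throughout the paper $G$ is the group we start from and $H$ is the group we end on. Given an algebraic embedding of one in the other and a unitary representation $\pi$ of $G$, put
\[
\pi_H=\begin{cases}\pi|_H&\text{if }H\subset G,\\ L^2\text{-}\Ind_G^H\pi&\text{if }G\subset H.\end{cases}
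\]
We write $\supp\Pi$ for the set of irreducible unitary representations weakly contained in $\Pi$.

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be classical groups, one embedded in the other, and let $\pi\in\Art_c(G)$. There is a type $c'$ such that
\[
\supp\pi_H\subset\Art_{c'}(H).
\]
The type $c'$ depends only on $c$ and on the embedding of the complexified groups.
\end{theorem}

In particular $c'$ does not depend on the real forms, on $\psi|_{W_\R}$, or on the member of the packet. For restrictions it is computed as follows. Give $X^*\otimes\R$ its standard inner product, and use it to identify weights with coweights. For a cocharacter $Y$ of $H_\C\subset G_\C$, let $Y^+$ be its dominant conjugate in $G_\C$.

\begin{theorem}\label{thm:type}
If $H\subset G$, then $c'$ is the shortest vector $\nu$ that satisfies
\[
\la\nu,Y\ra\ \ge\ \la\rho_H,Y\ra-\la\rho_G-c,Y^+\ra
\]
for all dominant cocharacters $Y$ of $H_\C$.
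\end{theorem}

The diagonal embedding gives the following.

\begin{corollary}
If $\pi_i\in\Art_{c_i}(H)$ for $i=1,2$, then $\supp(\pi_1\otimes\pi_2)\subset\Art_{c'}(H)$, where $c'$ is the point of the dominant cone nearest to $c_1+c_2-\rho_H$.
\end{corollary}

For another example, let $p+q=2n$, and let $\pi$ be a representation of $SO(p+1,q)$ whose type is a partition $(b_1,\dots,b_r)$ of $2n$ into even parts. Then the whole spectrum of $\pi|_{SO(p,q)}$ has type $(b_1-1,\dots,b_r-1,1^r)$.

\begin{remark}\label{rmk:outer}
On an even orthogonal factor, the endoscopic classification defines parameters and packets only up to the outer automorphism, and we take $\Art_c$ to be stable under it. The formula for $c'$ is then to be applied to a suitable representative of $c$, which may depend on $\pi$. This matters only for very even partitions. We do not treat quaternionic or exceptional groups $H$, and we do not determine which members of $\Art_{c'}(H)$ occur.
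\end{remark}

The substitute for the Ramanujan conjecture is a local statement. Call a weight $\kappa$ \emph{quasi-integral} if $\la\kappa,\ell\ra$ is an integer for every cocharacter $\ell$ for which it is real. Call an infinitesimal character $\lambda$ quasi-integral if $\lambda-\rho$ is. In \ref{cls:almost} we define the set $\Art^+(H)$ of representations of \emph{almost Arthur type}. These are the local components allowed by the known bounds towards the Ramanujan conjecture.

\begin{theorem}\label{thm:local}
Let $H$ be classical, and let $G$ be the group of real points of any connected reductive group containing $H$ or contained in $H$. Let $\pi$ be an irreducible unitary representation of $G$ with quasi-integral infinitesimal character. If $\supp\pi_H\subset\Art^+(H)$, then all coordinates of the infinitesimal characters in $\supp\pi_H$ have real part in $\frac12\Z$. Consequently $\supp\pi_H$ consists of representations of Arthur type.
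\end{theorem}

\subsection{Strategy of proof}

We apply the Burger-Sarnak principle at one real and one complex place. As in \cite{Clo,Ven}, a spherical representation at the auxiliary place fixes the type. This shows that $\supp\pi_H$ is of almost Arthur type with a single $c'$, and reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:local} (Section~\ref{sec:global}).

Suppose now that complementary series occur in $\pi_H$. They have a non-integral exponent along a suitable split cocharacter $Y$. This exponent need not be visible in the matrix coefficients of $\pi_H$, since more slowly decaying continuous spectrum may cancel it. Using translation functors, we construct elements of $U(\fh)$ that remove all larger exponents from the whole spectrum at once and keep the given one. The exponent then becomes a pole of the Laplace transform of a matrix coefficient of $\pi_H$. This pole is killed by a central element for the centralizer of $Y$ that vanishes at no quasi-integral weight (Section~\ref{sec:local}). Duflo's theorem on primitive ideals shows that no such element can kill a pole (Appendix~\ref{app}).

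The differential equations we use are those of Casselman and Wallach \cite[Chapter 4]{Wal}. Translation functors were used in a different way to prove integrality statements for discrete series of real spherical spaces in \cite{KKOS}.

\subsection{Results used from the endoscopic classification}\label{subsec:inputs}

We rely on \cite{Art,Mok}, whose remaining hypotheses are established in the preprints \cite{AGIKMS,HD}.

Locally, each member $\pi$ of a packet carries the character $\la\cdot,\pi\ra$ of a nonzero representation of the component group, which is an elementary $2$-group, and the endoscopic character identities hold. If $\psi$ factors through a Levi subgroup $M$, then $\Pi_\psi(G)$ consists of the constituents of the representations induced from $\Pi_\psi(M)$. For non-quasisplit real groups these facts are in \cite{MR18,MR19,MR20}. We also use the description of the packets recalled in \ref{cls:strings}.

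Globally, let $\mathbf G$ be the symplectic, special orthogonal or unitary group of a form over a number field. The stabilized trace formula and the stable multiplicity formula (\cite[Theorem 4.1.2]{Art}, \cite[Theorem 5.1.2]{Mok}) give
\begin{equation}\label{eq:STF}
I_{\rm disc}(f)=\sum_{\dot\psi}\ \sum_{(\mathbf G',\dot\psi')\mapsto\dot\psi}a(\mathbf G',\dot\psi')\prod_v f'_v(\dot\psi'_v).
\end{equation}
Here $\mathbf G'$ is an elliptic endoscopic group, and $f'_v(\dot\psi'_v)$ is the stable character of $\dot\psi'_v$ evaluated on the transfer of $f_v$. In the even orthogonal case each $f_v$ is symmetric under the outer automorphism. Suppose that $\dot\psi$ is discrete. Then its term is the trace of $f$ on a part of the discrete spectrum, and the inner sum is indexed by the global component group. Moreover, $a(\mathbf G',\dot\psi')$ is a positive number times a product of symplectic root numbers of pairs of constituents of $\dot\psi$. We do not assume the multiplicity formula for non-quasisplit groups. What we need is deduced from \eqref{eq:STF} in the manner of \cite{BC,Tai}.

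\section{Exponents}

\subsection{Representations of almost Arthur type}

\begin{clause}[Definition]\label{cls:almost}
Let $N$ bound the dimensions of the standard representations of the factors of $\widehat H$, and put $\eta=\frac12-\frac1{N^2+1}$. Consider a Levi subgroup $M$, an Arthur parameter $\psi_M$ of $M$ whose type in $H$ is $c$, and $x\in\fa_M^*$. We assume that in the standard representation the eigenvalues of $x$ lie in $[-\eta,\eta]$, and that $\psi_M|\cdot|^x$ and $\psi_M|\cdot|^{-x}$ become isomorphic there. Let $\Art^+_c(H)$ be the set of irreducible unitary subquotients of all the representations
\begin{equation}\label{eq:almost}
\bigoplus_{\sigma_M\in\Pi_{\psi_M}(M)}\Ind_P^H(\sigma_M\otimes e^x),
\end{equation}
with the convention of Remark~\ref{rmk:outer}. Put $\Art^+(H)=\bigcup_c\Art^+_c(H)$.

Each $\Art_c^+(H)$ is closed in the unitary dual. Indeed, we may take $\psi_M$ discrete. Along a convergent sequence the infinitesimal characters are bounded, so up to unitary twists only finitely many pairs $(M,\sigma_M)$ occur. A limit of subquotients of $\Ind(\sigma_M\otimes e^{\nu_n})$ with $\nu_n\to\nu$ is a subquotient of $\Ind(\sigma_M\otimes e^\nu)$.
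\end{clause}

\begin{clause}[Strings]\label{cls:strings}
Write the restriction of $\psi_M|\cdot|^x$ to $\C^\times$ as $(z/\bar z)^t(z\bar z)^{x+is}$, with $t\in\frac12X^*$ and $s$ real. After conjugating $c$, the infinitesimal character of \eqref{eq:almost} is
\[
\lambda=c+t+x+is.
\]
By \cite{MR17,MR18,MR19,MR20}, and \cite{Vog} for general linear groups, the class of \eqref{eq:almost}, with each $\sigma_M$ counted with its multiplicity in the packet, is an integral combination of virtual representations
\begin{equation}\label{eq:MR}
\Ind_{P_1}^H\mathcal R_\fq(\chi\otimes\sigma_u).
\end{equation}
Here $\fq=\mathfrak l+\mathfrak u$ is a parabolic subalgebra for the Levi factor of $P_1$, stable under the Cartan involution, and $\mathcal R_\fq$ is the Euler characteristic of normalized cohomological induction from $L=L_1\times H_u$. Further:
\begin{itemize}
\item $L_1$ is a product of unitary and general linear groups, and $\chi$ is a character of a cover of $L_1$ with differential $t+x+is$;
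\item $H_u$ is classical, and the infinitesimal character of $\sigma_u$ is the $H_u$-component of $c$;
\item $t$ is elliptic, and $\la t,\alpha^\vee\ra\ge0$ for the roots $\alpha$ of $\mathfrak u$.
\end{itemize}

Let $e_i$ be the standard cocharacters of the diagonal torus of $H_\C$. The \emph{coordinates} of a weight are its values on all the $\pm e_i$. The coordinates of $\lambda$ coming from $H_u$ lie in $\frac12\Z\cap[-N,N]$. The others fall into \emph{strings}
\[
t+x+is+\Big\{\frac{b-1}2,\frac{b-3}2,\dots,\frac{1-b}2\Big\},
\]
two opposite strings for each factor $GL_b$ of $L_{1,\C}$. Here $t,x,s$ denote the constant values of these weights on the string. We call $b$ the \emph{length}, and the first entry the \emph{top}. A string is \emph{bad} if $x\neq0$. A coordinate lies in a bad string exactly when its real part is not in $\frac12\Z$. By the symmetry required in \ref{cls:almost}, the multiset of bad strings of each factor of $H$ is stable under
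\begin{equation}\label{eq:sym}
(b,t,x,s)\longmapsto(b,-t,x,-s).
\end{equation}
We always regard $\sigma\in\Art^+(H)$ as equipped with such data.
\end{clause}

\subsection{Jacquet modules and translation}\label{subsec:jacquet}

Fix a maximal compact subgroup $K\subset H$ and a split cocharacter $Y$ on which the Cartan involution is $-1$. Put $a_u=\exp uY$. From now on $P=MN$ denotes the parabolic subgroup for which $M$ centralizes $Y$ and $\fn$ is the sum of the \emph{negative} eigenspaces of $\ad Y$. Fix an integer $k>|\la\rho(\fn),Y\ra|$.

For an algebra $\cA=\bigoplus_{i\in\Z}\cA^i$ graded by $\ad Y$, put $I_l=\sum_{i\le-l}\cA^i\cA$. For a Harish-Chandra module $V$, take $\cA=U(\fh)$. Then $V/I_kV$ is a Harish-Chandra module for $M$. An \emph{exponent} of $V$ is a weight $\mu$ such that $\mu+\rho(\fn)$ is the infinitesimal character of a constituent of $V/I_kV$. We regard the center $Z(\fm)$ of $U(\fm)$ as an algebra of polynomials in $\mu$. The \emph{$\mu$-component} of $v\in V$ is its image in the corresponding generalized eigenspace of $V/I_kV$.

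If $V$ is irreducible, this eigenspace is killed by a power of the maximal ideal of $\mu$ that does not depend on $V$. The same is true for the action of $Z(\fh)$ on $V\otimes E$, when $E$ is a fixed finite dimensional algebraic representation. Both facts follow from the Harish-Chandra homomorphism and Kostant's theorem on tensor products \cite{Kos}.

\begin{lemma}\label{lem:inward}
Every exponent of $\sigma\in\Art^+(H)$ has the form $w\lambda+\gamma$, where $\gamma$ is a sum of roots of $\fn$, and $w$ is an element of the Weyl group with $\la wt,Y\ra\le0$.
\end{lemma}

\begin{proof}
By \cite[\S2]{HS}, every Harish-Chandra module $V$ satisfies the formal identity
\[
\sum_{l\ge0}[I_lV/I_{l+1}V]=[S(\fn)]\cdot\sum_p(-1)^p[H_p(\fn,V)].
\]
In particular the left side is additive in $V$, and we may replace $\sigma$ by \eqref{eq:almost}. By Osborne's formula \cite[Theorem 3.6]{HS}, the alternating sum is read off from the character of $V$ along the rays $ha_u$, $u\gg0$, in the Cartan subgroups of $M$. It therefore suffices to write the Weyl numerator of the character of \eqref{eq:MR} near such a ray as $\sum_wn_we^{w\lambda}$, with $n_w=0$ unless $\la wt,Y\ra\le0$.

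Expand $\chi\otimes\sigma_u$ in standard characters of $L$. By induction in stages \cite[Chapter XI]{KV}, \eqref{eq:MR} becomes a combination of characters $\Ind(\Theta(\Psi,\kappa)\otimes e^\nu)$. Here $\Theta(\Psi,\kappa)$ is the coherent continuation to $\kappa$ of the discrete series attached to a positive system $\Psi$ of imaginary roots, and $\Psi$ contains the imaginary roots of $\mathfrak u$. Thus $t$ is $\Psi$-dominant. The coefficients $n_w$ of such a character do not change when $\nu$ varies or when $\kappa$ moves in a suitable lattice. If $\nu$ is imaginary and generic and $\kappa$ is strictly $\Psi$-dominant, the character is tempered, so $n_w\ne0$ implies $\la w\kappa,Y\ra\le0$. Adding large multiples of $t$ to $\kappa$ gives $\la wt,Y\ra\le0$.
\end{proof}

\begin{corollary}\label{cor:sph}
A spherical representation of a complex classical group lies in at most one of the sets $\Art_c^+$.
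\end{corollary}

\begin{proof}
The Langlands exponent of a spherical representation is the conjugate of $\lambda$ with dominant real part. Letting the direction of $Y$ tend to that of this real part, Lemma~\ref{lem:inward} gives $|\Re\lambda|\le|c+x|$. Since $|\Re\lambda|^2=|c+x|^2+|t|^2$, we get $t=0$. The largest coordinate of $\Re\lambda$ is then $\frac{b-1}2+x$ with $0\le x<\frac12$, where $b$ is the largest part of the partition. This determines $b$ and $x$. Removing the corresponding coordinates and repeating, we recover the partition.
\end{proof}

The next two lemmas show that translation detects the length of strings.

\begin{lemma}\label{lem:long}
Suppose that $\sigma\in\Art^+(H)$ has a string of length $b$ containing $y$. Then the infinitesimal character of every constituent of $\sigma\otimes E$ has at least $b$ distinct coordinates in $y+\Z$. Their distance from $y$ is bounded in terms of $E$.
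\end{lemma}

\begin{proof}
Tensoring \eqref{eq:MR} with $E$ replaces $\chi\otimes\sigma_u$ by $\chi\otimes\sigma_u\otimes E|_L$. Finite dimensional representations of $\mathfrak{gl}_b$ have regular infinitesimal character.
\end{proof}

Suppose that $Y$ has entries $0,\pm1$, so that it is a sum of some of the $\pm e_i$. The values of $\mu$ on these summands are its \emph{$Y$-coordinates}. They are permuted by the Weyl group of $M$, and their sum is $\la\mu,Y\ra$.

\begin{lemma}\label{lem:bad}
Suppose that $H$ has one factor, that $\sigma\in\Art^+(H)$ has a bad string, and that $b$ is the largest length of a bad string.
\begin{enumerate}
\item Some $\sigma\otimes E$ has a constituent whose infinitesimal character has at most $b$ distinct coordinates in each coset $y+\Z$ with $\Re y\notin\frac12\Z$.
\item Let $x_0>0$, and suppose that the multiset $J$ of tops of strings of length $b$ with $x>x_0$ is nonempty. Then for some $Y$ with entries $0,\pm1$ there is an embedding $\sigma\hookrightarrow\Ind_P^H\omega$, where $\omega$ has an infinitesimal character whose multiset of $Y$-coordinates is $J$.
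\end{enumerate}
\end{lemma}

\begin{proof}
The bad strings come from \emph{blocks} $\tau_i|\det|^{x_i}$ with $0<|x_i|<\frac12$, where $\tau_i$ is a unitary character of some $GL_{b_i}(\R)$ or $GL_{b_i}(\C)$, or a Speh representation of $GL_{2b_i}(\R)$. Any product $\tau$ of blocks is irreducible, since its product with its Hermitian dual is irreducible by \cite{Vog}.

We claim that $\sigma$ is the full representation induced from its blocks and from an irreducible $\sigma'$ without bad strings. For general linear groups this is again \cite{Vog}. In the other cases we may replace a block by its conjugate dual without changing the constituents. The entries of the infinitesimal character of a block are congruent modulo $\Z$, so we can arrange that their real parts all lie in $(0,\frac12)+\Z$. Then no coroot of the unipotent radical is integral on the infinitesimal character of $\tau\otimes\sigma'$. In this situation induction preserves irreducibility, because the factors of the long intertwining operator attached to these roots are isomorphisms \cite[\S3]{SpV}. This proves the claim. It follows that the blocks may be reordered and dualized freely.

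(1) Every algebraic representation of a Levi subgroup occurs in some $E$, so we may tensor the blocks separately. A Speh block is $\mathcal R_\fq(\chi)$ for a character $\chi$ of $GL_{b_i}(\C)$, and it has two strings on the positive side. Multiply $\chi$ by an algebraic character so that the two strings coincide, and call the result $\chi_0$. Then $\mathcal R_\fq(\chi_0)$ is nonzero, being a twist of $1\times\operatorname{sgn}(\det)$ \cite{Vog}. It occurs in a tensor product of the block, because a doubled string splits in only one way into two regular infinitesimal characters of $\mathfrak{gl}_{b_i}$. For each pair of opposite cosets $\pm y+\Z$, we can now twist the blocks by algebraic characters so that all strings in $y+\Z$ have the same top.

(2) A block is the Langlands subquotient attached to $b_i$ essentially square integrable representations, with real exponents $x_i+\frac{b_i-1}2,\dots,x_i+\frac{1-b_i}2$. An irreducible product of blocks is the Langlands subquotient attached to the union of these data. If $H$ is not a general linear group, take all $x_i>0$. The elements of $J$ correspond exactly to the data with exponent greater than $\frac{b-1}2+x_0$. The Langlands embedding of $\tau$ and induction in stages give the assertion. If $H$ is a general linear group, use the Langlands embedding of $\sigma$ itself, and let $Y$ be $-1$ on the data with exponent less than $-\frac{b-1}2-x_0$.
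\end{proof}

\subsection{Laplace transforms of matrix coefficients}

For smooth vectors $v,v'$ in a unitary representation $\Pi$ of $H$, put
\[
L_{v,v'}(z)=\int_0^\infty\la\Pi(a_u)v,v'\ra\,e^{-(z+\la\rho(\fn),Y\ra)u}\,du,\qquad\Re z\gg0.
\]

\begin{clause}[The differential equation]\label{cls:ode}
Let $\cA$ be a graded $*$-algebra of operators on a space of smooth vectors, containing the image of $U(\fh)$. Assume that
\[
\la\Pi(a_u)\xi v,v'\ra=e^{lu}\la\Pi(a_u)v,\xi^*v'\ra\qquad(\xi\in\cA^l).
\]
Then $L_{\xi v,v'}$ is holomorphic on $\Re z>0$ for $\xi\in I_k$. Suppose that $p(Y)\in I_1$ for a polynomial $p$. For $\xi\in\cA^{-l}$ we have $p(Y+l)\xi=\xi p(Y)\in I_{l+1}$. Hence $p_k(Y)\in I_k$, where $p_k(T)=\prod_{l=0}^{k-1}p(T+l)$. Integration by parts gives
\begin{equation}\label{eq:ode}
p_k\big(z+\la\rho(\fn),Y\ra\big)L_{v,v'}(z)=L_{p_k(Y)v,v'}(z)+(\text{a polynomial in }z).
\end{equation}
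So $L_{v,v'}$ is meromorphic on $\Re z>0$. We only consider it on this half plane.
\end{clause}

\begin{lemma}\label{lem:laplace}
Let $\sigma$ be irreducible and unitary, and let $v,v'$ be $K$-finite.
\begin{enumerate}
\item Each pole of $L_{v,v'}$ is of the form $\la\mu,Y\ra$, where $v$ has nonzero $\mu$-component. Its order is at most a constant $d$ independent of $\sigma$.
\item Let $\Omega$ be open, and let $\zeta$ range over a bounded set. If $L_{v,v'}$, or $(z-\zeta)^dL_{v,v'}$, is holomorphic on $\Omega$, then on each compact subset of $\Omega$ it is bounded by $C\|v\|_m\|v'\|_m$. The constant $C$ and the Sobolev norm $\|\cdot\|_m$ are independent of $\sigma$.
\item Suppose that $\sigma\subset\Ind_P^H\omega$, where $\omega$ has infinitesimal character $\mu$ with $\Re\la\mu,Y\ra>0$. If $v(1)\neq0$, then $L_{v,v'}$ has a pole at $\la\mu,Y\ra$ for some $v'$.
\end{enumerate}
\end{lemma}

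\begin{proof}
Since $Z(\fm)$ is finite over $Z(\fh)$, there is a monic $p$ with coefficients in $Z(\fh)$ and $p(Y)\in I_1$. This bounds the order of the poles. Replacing $p_k$ in \eqref{eq:ode} by the minimal polynomial of $Y$ on the image of $v$ in $V/I_kV$ gives their location.

For the universal $p$, the right side of \eqref{eq:ode} is locally bounded by $C\|v\|_m\|v'\|_m$. Given a point and $\delta>0$, some circle around the point of radius between $\delta/2$ and $\delta$ stays at distance at least $\delta/(4\deg p_k+4)$ from the roots of $p_k$. The maximum principle on this circle gives (2).

For (3), take a smooth vector $v'$ of the Hermitian dual of $\Ind_P^H\omega$ with compact support in the open cell. As $u\to\infty$,
\[
e^{-\la\mu+\rho(\fn),Y\ra u}\la\sigma(a_u)v,v'\ra=\int_{\bar N}\la v(a_u^{-1}\bar na_u),v'(\bar n)\ra\,d\bar n\longrightarrow\Big\la v(1),\int_{\bar N}v'\Big\ra.
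\]
We can make the limit nonzero, and then there is a pole. By \eqref{eq:ode} the principal part is continuous in $v'$, so a $K$-finite $v'$ also gives a pole.
\end{proof}

\begin{clause}[The algebra acting on $\pi_H$]\label{cls:algebra}
Let $\pi$ be irreducible and unitary, with $G$ as in Theorem~\ref{thm:local}. If $H\subset G$, choose a maximal compact subgroup of $G$ containing $K$. Let $\cD$ be the Harish-Chandra module of $\pi$, and let $\cA$ be the image of $U(\fg)$ in $\operatorname{End}\cD$. If $G\subset H$, let $\cD$ be the space of $K$-finite smooth sections with compact support on $G\backslash H$. Let $\cA$ be generated by $U(\fh)$ and by multiplication by the regular functions on $G_\C\backslash H_\C$.

In both cases $\cD$ is a dense space of $K$-finite smooth vectors of $\pi_H$, and $\cA$ is a Noetherian algebra as in \ref{cls:ode}. Let $\cQ$ be the set of $q\in Z(\fm)$ such that $q(\mu)\ne0$ whenever $\mu-\rho_H$ is quasi-integral. The following is proved in Appendix~\ref{app}.
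\end{clause}

\begin{proposition}\label{prop:algebra}
\begin{enumerate}
\item The functions $L_{v,v'}$ with $v,v'\in\cD$ are meromorphic, with poles in a finite set $\Xi$ independent of $v$ and $v'$.
\item Assume that $\pi$ has quasi-integral infinitesimal character. Let $r>0$, $\xi\in\cA$ and $q\in\cQ$. If $L_{q\xi v,v'}$ is regular at $r$ for all $v,v'\in\cD$, then so is $L_{\xi v,v'}$.
\end{enumerate}
\end{proposition}

Write $\pi_H=\int\sigma\,dm(\sigma)$, with repetitions allowed. For $v\in\cD$, almost all components $v(\sigma)$ are $K$-finite. The components of a suitable countable subset of $\cD$ span the Harish-Chandra module of almost every $\sigma$. The next lemma says that isolated real poles cannot cancel in this integral.

\begin{lemma}\label{lem:nocancel}
Let $v\in\cD$ and $0<r_0<r$. Assume that there is a measurable real function $\zeta\le r$ such that, for almost all $\sigma$, the functions $L_{v(\sigma),v'}$ have no pole in $\Re z>r_0$ other than $\zeta(\sigma)$. For an open interval $I\subset(r_0,\infty)$, the following are equivalent.
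\begin{enumerate}
\item No $L_{v,v'}$ with $v'\in\cD$ has a pole in $I$.
\item For almost all $\sigma$, no $L_{v(\sigma),v'}$ has a pole in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $I\subset(r_1,\infty)$ with $r_1>r_0$, and that $v'$ has a fixed $K$-type. On a $K$-type of $\sigma$, Sobolev norms are comparable to powers of the Casimir eigenvalue. So the bound in Lemma~\ref{lem:laplace}(2) may be replaced by $C\|v(\sigma)\|_{2m}\|v'(\sigma)\|$.

If $\zeta(\sigma)>r_1$, write the principal part at $\zeta(\sigma)$ as $\sum_{l=0}^{d-1}(z-\zeta(\sigma))^{-l-1}\la v_l(\sigma),v'(\sigma)\ra$. Otherwise put $v_l(\sigma)=0$. By the bound and Cauchy's formula, the fields $v_l$ are square integrable, and the remainders integrate to a holomorphic function on $\Re z>r_1$. Up to this function, $L_{v,v'}$ is the Cauchy transform of the distribution on $\R$ given by
\[
\varphi\longmapsto\int\Big\la\sum_l\frac{\varphi^{(l)}(\zeta(\sigma))}{l!}v_l(\sigma),\,v'(\sigma)\Big\ra dm(\sigma).
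\]
A Cauchy transform extends holomorphically across $I$ exactly when the distribution vanishes on $I$. As $\cD$ is dense, (1) says that $\sum_l\varphi^{(l)}(\zeta)v_l/l!=0$ almost everywhere for each $\varphi\in C_c^\infty(I)$. Using countably many $\varphi$, this means that $v_l(\sigma)=0$ for almost all $\sigma$ with $\zeta(\sigma)\in I$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and \ref{thm:type}}\label{sec:global}

This section deduces the two theorems from Theorem~\ref{thm:local}, whose proof occupies Section~\ref{sec:local}.

\subsection{Automorphic representations}

Each classical group has a standard model over $\Q$, defined using $\Q(i)$ and, in the orthogonal and unitary cases, forms with diagonal entries $\pm1$. Homomorphisms of reductive groups are rigid. So after a conjugation our embedding is defined, between the standard models, over a number field $F_0\subset\R$.

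Consider all number fields $F\supset F_0$ with a real place $v_0$ and a complex place $v_1$, both lying over the given place of $F_0$. Then $\mathbf G(F_{v_0})\times\mathbf G(F_{v_1})=G\times G_\C$. We call a unitary representation of $G\times G_\C$ \emph{automorphic} if it is weakly contained in the sum of all the spaces $L^2(\mathbf G(F)\backslash\mathbf G(\BA_F))$. A type $c$ of $G$ gives the type $(c,c)$ of $G_\C$, which we also call $c$.

The theorem of Burger-Sarnak \cite[Theorem 1.1]{BS} states that restriction and induction preserve automorphic representations. Their proof for induction, by shrinking congruence subgroups, applies to reductive groups. For restriction one reduces to their semisimple setting: automorphy passes to the derived group by real approximation, and a representation is weakly contained in the one induced from its restriction to the derived group.

\begin{proposition}\label{prop:upper}
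An irreducible automorphic representation of $H\times H_\C$ lies in $\Art^+_c(H)\times\Art^+_c(H_\C)$ for some $c$.
\end{proposition}

\begin{proof}
We may assume that $H$ has one factor. The union of these products is closed. By Langlands' spectral decomposition, it suffices to consider the constituents of representations unitarily induced from the discrete spectra of Levi subgroups. We claim that each of them has a global parameter $\dot\psi$ such that its archimedean components are subquotients of the representations \eqref{eq:almost} attached to the $\dot\psi_v$. For general linear groups this is \cite{MW}.

In the other cases we may assume the claim for representations induced from proper Levi subgroups, by induction on the dimension. Any other discrete automorphic representation has a positive coefficient in $I_{\rm disc}$. By linear independence of characters, it occurs in some term on the right of \eqref{eq:STF}. The local character identities, and their compatibility with parabolic induction, then give the claim.

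The cuspidal constituents of $\dot\psi$ are unitary, which gives the symmetry in \ref{cls:almost}. The bound by $\eta$ is that of Luo-Rudnick-Sarnak \cite{LRS}, extended to all places in \cite{MS}. Finally, $\dot\psi$ has the same partition at $v_0$ and at $v_1$.
\end{proof}

Let $\pi_c$ be the irreducible spherical representation of $G_\C$ with infinitesimal character $(c,c)$. It lies in $\Art_c(G_\C)$.

\begin{proposition}\label{prop:lower}
If $\pi\in\Art_c(G)$, then $\pi\otimes\pi_c$ is automorphic, for a representative $c$ as in Remark~\ref{rmk:outer}.
\end{proposition}

\begin{proof}
We may assume that $G$ has one factor. Then $\pi$ is a summand of a representation induced from unitary characters and Speh representations of general linear groups and from some $\pi_0\in\Pi_{\psi_0}(G_0)$, with $\psi_0$ discrete. Unitary Hecke characters of $F$ or $F(i)$ approximate any prescribed unitary characters at the places over $v_0$ and $v_1$. Automorphic induction and \cite{MW} therefore settle the general linear factors. By the theory of Eisenstein series, it remains to treat $\pi_0$.

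Enlarge $F$ so that $\sqrt7\in F$. Then $-1$ is a square at the places over $2$, and $\mathbf G_0$ is quasisplit at all finite places. A summand of $\psi_0$ is a representation of $SL_2(\C)$ tensored with a trivial character, a sign character, a character $(z/\bar z)^t$, or the representation of $W_\R$ induced from such a character. We globalize the sign character by the quadratic character of $F(i)/F$. We globalize $(z/\bar z)^t$ by a conjugate self-dual Hecke character of $F(i)$ which equals $(z/\bar z)^t$ over every real place, and is unramified and arbitrarily close to $1$ over $v_1$. This is possible because $\prod_{v\mid\infty}U(1)(F_v)$ injects into $U(1)(F)\backslash U(1)(\BA_F)$. The condition on determinants involves only powers of the quadratic character of $F(i)/F$, so it can be checked at $v_0$. We obtain a discrete global parameter $\dot\psi$ that equals $\psi_0$ at every real place.

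Fix a Whittaker datum and a pure inner twist over $F$. Let $S$ be a finite set of places containing the archimedean ones, outside which all the data are unramified. Choose $\pi_v\in\Pi_{\dot\psi_v}$ for $v\in S$, equal to $\pi_0$ at the real places and spherical at $v_1$.

Now pass to a quadratic extension $F'/F$ in which all places of $S$ split. The parameter stays discrete, because it is discrete at $v_0$. The root numbers in \eqref{eq:STF} are those of symplectic representations of $W_{F'}$. Their local factors are $1$ outside $S$, and over $S$ they come in equal pairs of signs. So all coefficients $a(\mathbf G',\dot\psi')$ are positive.

Take the representation with component $\pi_v$ at both places over each $v\in S$. Elsewhere take the member that is spherical for the hyperspecial subgroup adapted to the Whittaker datum, whose pairing is trivial. Its coefficient in \eqref{eq:STF} has the form
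\[
\sum_{g}a_g\prod_{v\in S}\la g,\pi_v\ra^2,\qquad a_g>0,
\]
where $g$ runs over the global component group. The pairings are real and are nonzero at $g=1$, so the coefficient is positive. Hence this representation occurs in the discrete spectrum, up to outer automorphisms at each place in the even orthogonal case. The outer automorphism is rational, so we can arrange that the component over $v_0$ is $\pi_0$. Letting the characters over $v_1$ tend to $1$ finishes the proof.
\end{proof}

\subsection{The support}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:lower} and the theorem of Burger-Sarnak, $\pi_H\otimes(\pi_c)_{H_\C}$ is automorphic. The second factor has nonzero vectors fixed by a maximal compact subgroup, so its support contains a spherical representation $\sigma_1$. Fix one, depending only on $c$ and the complex embedding. For every $\sigma\in\supp\pi_H$, the representation $\sigma\otimes\sigma_1$ is automorphic. By Proposition~\ref{prop:upper} and Corollary~\ref{cor:sph},
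\begin{equation}\label{eq:plus}
\supp\pi_H\subset\Art^+_{c'}(H),
\end{equation}
where $c'$ is the type of $\sigma_1$.

Write $\pi$ as a summand of $\Ind\pi_1$, where $\pi_1$ belongs to the packet of a discrete parameter of a Levi subgroup $G_1$. Discrete parameters of symplectic, orthogonal and unitary groups have good parity. So the infinitesimal character of $\Ind(\pi_1\otimes e^{i\nu})$ lies in
\[
\rho_G+X^*+\nu_1+i(\nu_2+\nu)
\]
for some fixed $\nu_1,\nu_2\in\fa_{G_1}^*$. If $\nu\in\fa^*_{G_1}$ avoids countably many hyperplanes, every cocharacter vanishing on $\nu_2+\nu$ vanishes on $\fa_{G_1}^*$. The infinitesimal character is then quasi-integral.

The summands of these induced representations are of Arthur type. Thus \eqref{eq:plus} and Theorem~\ref{thm:local} apply to them. Now $\pi$ is weakly contained in their direct sum, and restriction and induction preserve weak containment. By continuity of the infinitesimal character, all coordinates occurring in $\supp\pi_H$ have real part in $\frac12\Z$. So there are no bad strings in \eqref{eq:plus}. This means that $x=0$.
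\end{proof}

\subsection{The type}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Put $\Phi(Y)=\la\rho_H,Y\ra-\la\rho_G-c,Y^+\ra$. The weight $\rho_G-c$ is dominant, since the labels of a weighted Dynkin diagram are at most $2$. Hence $\Phi$ is superadditive.

Let $v$ be the spherical vector of $\pi_c$. Apply Theorem~\ref{thm:main} to $H_\C\subset G_\C$. By Corollary~\ref{cor:sph} and its proof, the spectral measure of $v$ is carried by spherical representations with parameters $c''+is$. Here $c''$ runs over the dominant representatives of $c'$, and $s\perp c''$. Let $\mathcal C$ be the set of those $c''$ that occur with positive measure. Its elements have the same length.

Up to polynomial factors, the spherical function $\la\pi_c(a_u)v,v\ra$ has size $e^{2u\la c-\rho_G,Y^+\ra}$. The spherical function of $H_\C$ with parameter $c''+is$ has size at most $e^{2u\la c''-\rho_H,Y\ra}$. Therefore
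\begin{equation}\label{eq:majorant}
\Phi(Y)\le\max_{c''\in\mathcal C}\la c'',Y\ra\qquad(Y\text{ dominant}).
\end{equation}
If $c'=0$ we are done. Otherwise fix $c''\in\mathcal C$, and take $Y=2c''$ and $r=2\la c'',Y\ra$. For the representations above, every number $\la\mu,Y\ra$ either equals $r$ or has real part less than $r$ by a fixed amount. For those with parameter $c''+is$, the Langlands embedding and Lemma~\ref{lem:laplace}(3) give a pole at $r$. By Lemma~\ref{lem:nocancel}, some $L_{v,v'}$ has a pole at $r$. But the integral defining $L_{v,v'}$ converges for $\Re z>2\Phi(Y)$, since all coefficients of the Harish-Chandra module of $\pi_c$ obey the same upper bound as its spherical function. Hence $\Phi(c'')\ge|c''|^2$.

If $\mathcal C$ contained two elements, superadditivity at their sum would contradict \eqref{eq:majorant}. So $\mathcal C$ has one element, which we take as the representative $c'$. It satisfies the inequalities of the theorem by \eqref{eq:majorant}. Any $\nu$ satisfying them has $\la\nu,c'\ra\ge|c'|^2$, so $|\nu|\ge|c'|$, with equality only for $\nu=c'$.
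\end{proof}

\section{Exclusion of complementary series}\label{sec:local}

We now prove Theorem~\ref{thm:local}. The set $\Art^+(H)$ is covered by countably many families of induced representations, so we can choose the data of \ref{cls:strings} measurably in $\pi_H=\int\sigma\,dm(\sigma)$. It suffices to show that almost no $\sigma$ has a bad string, since the condition on real parts is closed. Suppose the contrary. Fix a factor of $H$ in which bad strings occur with positive measure. All strings, coordinates and cocharacters below are taken from this factor.

\begin{clause}[The extremal strings]
Let $b$ be the largest length of a bad string that occurs with positive measure. Let $\theta$ be the essential supremum of $x$ over the strings of length $b$, and put $\beta=\frac{b-1}2+\theta$. Since $0<\theta\le\eta<\frac12$, we have
\begin{equation}\label{eq:beta}
2\beta\notin\Z.
\end{equation}
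For $0<\eps<\theta$, let $J_\eps(\sigma)$ be the multiset of tops of the strings of length $b$ with $x>\theta-\eps$. The essential supremum of $|J_\eps(\sigma)|$ is a positive integer, and it is monotone in $\eps$. Choose $\eps_0<\theta$ so that it has a constant value $j$ for $\eps\le\eps_0$. Put
\[
r=j\beta,\qquad T_\eps=\{\sigma:|J_\eps(\sigma)|=j\}.
\]
Each $T_\eps$ with $\eps\le\eps_0$ has positive measure. We discard the null set on which one of these essential bounds fails.

For $\sigma\in T_{\eps_0}$, let $\zeta(\sigma)$ be the sum of the elements of $J_{\eps_0}(\sigma)$. By \eqref{eq:sym} it is \emph{real}. We have $\zeta\le r$, and $\zeta>r-j\eps$ on $T_\eps$. Put $\zeta=0$ outside $T_{\eps_0}$.

Lemma~\ref{lem:bad}(2), applied to $J_{\eps_0}(\sigma)$, attaches a cocharacter to each $\sigma\in T_{\eps_0}$. Up to conjugacy there are only finitely many possibilities. Fix one, $Y$, that is attached to a subset $T'_\eps\subset T_\eps$ of positive measure for every $\eps\le\eps_0$. We use the notation of \S\ref{subsec:jacquet} for this $Y$. There are exactly $j$ $Y$-coordinates.
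\end{clause}

\begin{clause}[Removing the larger exponents]
For a finite dimensional algebraic representation $E$, fix a large integer $n_E$. Let $\mathcal Z_E\subset\operatorname{Spec}Z(\fm)\times\operatorname{Spec}Z(\fh)$ be the set of pairs $(\mu,\lambda')$ for which some $Y$-coordinate $y$ of $\mu$ satisfies one of the following conditions:
\begin{itemize}
\item $y\in\frac12\Z$ and $|y|\le n_E$;
\item more than $b$ of the numbers $y+l$, with $l\in\Z$ and $|l|\le n_E$, are coordinates of $\lambda'$.
\end{itemize}
This set is Zariski closed.

The action of $Z(\fh)$ on tensor products with $E$ is given by a homomorphism $\Delta:Z(\fh)\to U(\fh)\otimes\operatorname{End}E$. For $f=\sum f'_l\otimes f''_l\in Z(\fm)\otimes Z(\fh)$, form the matrix $\sum f'_l\,\Delta(f''_l)$. Its entries lie in $U(\fh)$. Let $\mathcal S$ be the span of all these entries, for all $E$ and all $f$ in a sufficiently high power of the ideal of $\mathcal Z_E$, the power depending only on $E$. Then $\mathcal S$ has countable dimension and is stable under left multiplication by $Z(\fm)$.
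\end{clause}

\begin{lemma}\label{lem:kill}
Let $\xi\in\mathcal S$, and let $v$ lie in the Harish-Chandra module $V$ of $\sigma$. Suppose that $\xi v$ has nonzero $\mu$-component, with $\Re\la\mu,Y\ra>r-\eps_0$. Then $\sigma\in T_{\eps_0}$, and the multiset of $Y$-coordinates of $\mu$ is $J_{\eps_0}(\sigma)$. In particular $\la\mu,Y\ra=\zeta(\sigma)$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is an entry of the matrix attached to $E$ and $f$. The algebra $Z(\fm)\otimes Z(\fh)$ acts on $\operatorname{Hom}_\C(V\otimes E,\,V/I_kV\otimes E)$, the first factor through the target and the second through the source. Applying $f$ to the natural projection gives a map, one of whose entries is $v\mapsto\xi v$ modulo $I_kV$. By the uniform bounds recalled in \S\ref{subsec:jacquet}, $f$ kills the generalized eigenspaces at the points of $\mathcal Z_E$. So $(\mu,\lambda')\notin\mathcal Z_E$ for some infinitesimal character $\lambda'$ of $\sigma\otimes E$.

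Write $\mu=w\lambda+\gamma$ as in Lemma~\ref{lem:inward}. Then
\begin{equation}\label{eq:bound}
r-\eps_0<\Re\la\mu,Y\ra\le\la w(c+x),Y\ra+\la\gamma,Y\ra.
\end{equation}
Every root of $\fn$ is at most $-1$ on $Y$, so $\gamma$ is bounded independently of $\sigma$. We take $n_E$ large compared with this bound, with $N$, and with the bound in Lemma~\ref{lem:long}. Then the first condition defining $\mathcal Z_E$ shows that no $Y$-coordinate of $w\lambda$ comes from $H_u$. The second condition and Lemma~\ref{lem:long} show that none lies in a string of length greater than $b$.

On a string of length less than $b$, the entries of $c+x$ are at most $\frac{b-2}2+\eta<\frac{b-1}2$. On a string of length $b$ they are at most $\beta$, and only the top can exceed $\frac{b-1}2$. Since $r=j\beta$, the inequality \eqref{eq:bound} forces $\gamma=0$. It also forces each $Y$-coordinate of $w(c+x)$ to exceed $\beta-\eps_0$, which is greater than $\frac{b-1}2$. So the $j$ $Y$-coordinates of $\mu$ belong to $J_{\eps_0}(\sigma)$. This multiset has at most $j$ elements.
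\end{proof}

\begin{lemma}\label{lem:survive}
For $\sigma\in T'_{\eps_0}$ there are $\xi\in\mathcal S$ and $v,v'\in V$ such that $L_{\xi v,v'}$ has a pole at $\zeta(\sigma)$.
\end{lemma}

\begin{proof}
Take $E$ and an infinitesimal character $\lambda'$ as in Lemma~\ref{lem:bad}(1). Take $\sigma\subset\Ind_P^H\omega$ as in Lemma~\ref{lem:bad}(2), and let $\mu$ be the infinitesimal character of $\omega$. The $Y$-coordinates of $\mu$ have real parts outside $\frac12\Z$, so $(\mu,\lambda')\notin\mathcal Z_E$. Choose $f$ as in the definition of $\mathcal S$ with $f(\mu,\lambda')\neq0$.

The element $f(\mu,\cdot)\in Z(\fh)$ does not kill $V\otimes E$. Its image is a nonzero submodule. The contraction of this submodule with $E^*$ is a nonzero submodule of $V$, hence all of $V$. So there are an entry $\xi_0$ of $\Delta(f(\mu,\cdot))$ and a vector $v\in V$ with $(\xi_0v)(1)\ne0$. Let $\xi\in\mathcal S$ be the corresponding entry of the matrix of $f$. Evaluation at $1$ transforms under $Z(\fm)$ by $\mu$, so $(\xi v)(1)=(\xi_0v)(1)$. Now apply Lemma~\ref{lem:laplace}(3).
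\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemmas~\ref{lem:kill} and \ref{lem:laplace}(1), every vector $\xi v$ with $\xi\in\mathcal S$ and $v\in\cD$ satisfies the hypothesis of Lemma~\ref{lem:nocancel}, with $r_0=r-\eps_0$. Choose $\eps<\eps_0$ so that the interval $I=(r-\eps,r+\eps)$ contains no point of the finite set $\Xi$ other than possibly $r$.

First apply Lemma~\ref{lem:nocancel} to the interval $(r-\eps,r)$, which misses $\Xi$. For each $\xi$ and $v$, it shows that almost every $\sigma$ for which some $L_{\xi v(\sigma),v'}$ has a pole in $I$ satisfies $\zeta(\sigma)=r$.

Next, $\zeta$ takes values in $I$ on $T'_{\eps/j}$. By Lemma~\ref{lem:survive} and countability, there are $\xi_1\in\mathcal S$ and $v_1\in\cD$ such that $\xi_1v_1(\sigma)$ gives a pole in $I$ for a set of $\sigma$ of positive measure. By Lemma~\ref{lem:nocancel},
\begin{equation}\label{eq:pole}
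L_{\xi_1v_1,v'}\text{ has a pole at }r\text{ for some }v'\in\cD.
\end{equation}

Finally, define $q_0\in Z(\fm)$ by
\[
q_0(\mu)=\prod_{y,y'}(y+y'-2\beta),
\]
where $y$ and $y'$ run independently over the $Y$-coordinates of $\mu$. Any two coordinates of $\rho_H$ in our factor have an integer sum. So $q_0\in\cQ$ by \eqref{eq:beta}. If $\zeta(\sigma)=r$, then all strings contributing to $J_{\eps_0}(\sigma)$ have $x=\theta$. By \eqref{eq:sym}, two of their tops, possibly the same one taken twice, add up to $2\beta$. Thus $q_0$ vanishes at the exponents of such a $\sigma$ that appear in Lemma~\ref{lem:kill}. A fixed power $q$ of $q_0$ kills the corresponding components.

It follows that for every $v\in\cD$ and almost every $\sigma$, the vector $q\xi_1v(\sigma)$ gives no pole in $I$. By Lemma~\ref{lem:nocancel}, $L_{q\xi_1v,v'}$ is regular at $r$ for all $v,v'\in\cD$. By Proposition~\ref{prop:algebra}(2), this contradicts \eqref{eq:pole}.
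\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:algebra}}\label{app}

In this appendix all groups are complexified. Let $\lambda_\pi$ be the infinitesimal character of $\pi$, let $W_G$ be the Weyl group of $G$, and put
\[
\bar\cA=\cA^0/(\cA^0\cap I_1)=\cA^0\Big/\sum_{l>0}\cA^{-l}\cA^{l}.
\]
Such algebras are known as Cartan subquotients in the theory of category $\mathcal O$.

\begin{lemma}\label{lem:cartan}
The image of $Y$ in $\bar\cA$ is algebraic over $\C$. If $\lambda_\pi$ is quasi-integral, then $\bar\cA q\bar\cA=\bar\cA$ for every $q\in\cQ$.
\end{lemma}

\begin{proof}
For the second assertion it suffices to find, for each maximal ideal of $\bar\cA$, a module over the quotient that contains a highest weight vector for $\fm$ of quasi-integral weight. Indeed, $q$ acts on such a vector by a nonzero scalar.

\emph{Restriction.} Let $\fm_G$ be the centralizer of $Y$ in $\fg$. Then $\bar\cA$ is a quotient of $U(\fm_G)$. The image of $Z(\fm_G)$ is finite dimensional, by the Harish-Chandra homomorphism, and it contains $Y$. By Duflo's theorem \cite{Duf}, a maximal ideal of $\bar\cA$ annihilates a simple highest weight module of $\fm_G$. We take the Borel subalgebra to contain one of $\fm$. The highest weight lies in $W_G\lambda_\pi-\rho_G+X^*$, so it is quasi-integral. So is its restriction to a maximal torus of $M$.

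\emph{Induction.} Let $\mathcal X=G\backslash H$. Then $\cA$ is a quotient of $\tilde\cA=\mathcal O(\mathcal X)\rtimes U(\fh)$. The center $Z(\fg)$ maps to the center of $\tilde\cA$, as the invariant sections of the bundle of enveloping algebras of the stabilizers. It acts on $\cD$ by $\lambda_\pi$. The fixed locus $\mathcal X^Y$ is a finite union of closed orbits $M_i\backslash M$, where $M_i$ is the centralizer of $Y$ in a conjugate $G_i$ of $G$ containing $Y$. By the Poincar\'e-Birkhoff-Witt theorem,
\[
\tilde\cA^0/(\tilde\cA^0\cap I_1)=\prod_iR_i,\qquad R_i=\mathcal O(M_i\backslash M)\rtimes U(\fm).
\]
The center of $R_i$ is $Z(\fm_i)$, so we obtain homomorphisms $\phi_i:Z(\fg)\to Z(\fm_i)$.

We claim that $\phi_i$ is the unnormalized Harish-Chandra homomorphism, twisted by an algebraic character of $M_i$. Use the antiautomorphism of $\tilde\cA$ that fixes functions and is $-1$ on $\fh$. It allows us to compute $\phi_i$ on the vectors killed by $\tilde\cA^{<0}$ in left modules. Take the vector bundle attached to an irreducible algebraic representation $E$ of $G_i$, and its local cohomology along the closed $P$-orbit through $M_i\backslash M$. The vectors killed by $\tilde\cA^{<0}$ are the sections over $M_i\backslash M$ of the bundle with fiber $E^{\fn\cap\fg_i}\otimes\det(\text{normal space})$. This proves the claim at the infinitesimal characters of all such $E$, which are Zariski dense.

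Hence each $Z(\fm_i)$ has finite dimensional image in $\bar\cA$. Since $Y\in Z(\fm_i)$, the first assertion follows.

An ideal of $R_i$ is generated by the sections of the bundle attached to an ideal of $U(\fm_i)$. One sees this by taking commutators with functions, which lowers the order in the directions transverse to the stabilizer. So a maximal ideal of $\bar\cA$ comes from a maximal ideal of some $U(\fm_i)$. By Duflo's theorem and the claim, that ideal annihilates a simple module $L(\kappa)$ with quasi-integral highest weight $\kappa$, for a Borel pair $T_i\subset B_i$ of $M_i$.

Choose a Borel pair $T\subset B$ of $M$ containing it. Extend $\kappa$ to a weight $\tilde\kappa$ by an algebraic retraction $T\to T_i$. Then $\tilde\kappa$ is quasi-integral. The module $L(\kappa)$ is $B_i$-integrable after twisting by $-\kappa$. So we may form the module of delta sections with values in $L(\kappa)$ along the orbit $B_i\backslash B\subset M_i\backslash M$, that is, the direct image in the sense of $D$-modules. It is a nonzero $R_i$-module killed by our maximal ideal, and it is $B$-integrable after twisting by $-\tilde\kappa$. It therefore contains a highest weight vector with weight in $\tilde\kappa+X^*$.
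\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Part (1) follows from Lemma~\ref{lem:cartan} and \ref{cls:ode}.

For (2), let $\fr$ be the set of $\xi\in\cA$ such that $L_{\xi v,v'}$ is regular at $r$ for all $v,v'\in\cD$. It is a right ideal containing $I_k$. It is stable under left multiplication by $\cA^0$, because $L_{\xi v,v'}=L_{v,\xi^*v'}$ for $\xi\in\cA^0$. In particular it is stable under $\ad Y$. So $\mathcal B=\cA/\fr$ is a graded $(\cA^0,\cA)$-bimodule whose degrees are bounded below. We must show that the set $\mathcal T$ of its elements killed on the left by some member of $\cQ$ is zero.

The adjoint action of $\fm$ on $\mathcal B$ is algebraic. Suppose that $q\xi=0$, and let $E$ be the finite dimensional module generated by $\xi$ under this action. The $U(\fm)$-bimodule generated by $\xi$ is a quotient of $(U(\fm)/qU(\fm))\otimes E$. By \cite{Kos}, it is killed on the right by a product of translates of $q$ by elements of $X^*$, which we may take invariant under the Weyl group of $M$. This product lies in $\cQ$. By symmetry, $\mathcal T$ is also the set of elements killed on the right by some member of $\cQ$. Since $\cQ$ is closed under products, $\mathcal T$ is a graded sub-bimodule.

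Suppose that $\mathcal T\neq0$, and let $\mathcal T^l$ be its piece of lowest degree. It is killed on the right by $\cA^{<0}$, so it is a right $\bar\cA$-module. As $\cA$ is Noetherian, $\cA^l$ is a Noetherian left $\cA^0$-module. Hence $\mathcal T^l$ is finitely generated on the left, and a single $q\in\cQ$ kills it on the right. By Lemma~\ref{lem:cartan}, $\mathcal T^l=\mathcal T^l\bar\cA q\bar\cA=0$. This is a contradiction.
\end{proof}

\end{document}
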